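# Mapping class groups act faithfully on solvable groups of derived length four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be the fundamental group of a compact orientable surface of negative Euler characteristic. We prove that a simple closed curve is determined by its conjugacy class in $\pi/\pi^{(4)}$, and that the mapping class group acts faithfully on this solvable quotient. The braid group $B_n$ acts faithfully on the free solvable group $F_n/F_n^{(3)}$ for every $n$. Lowering either bound by one would prove that the Gassner representation is faithful.

## 1. Introduction

Write $M'=[M,M]$, $M^{(1)}=M'$ and $M^{(d+1)}=(M^{(d)})'$.

Shpilrain [18] studied which automorphisms of a free group $F_n$ become trivial on a quotient $F_n/R$. He proved that for $n=2$ and $R\subseteq F_2'$ they are all inner. He singled out the case $R=F_n''$ in higher rank because of its connection with the Gassner representation.

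For $n\ge3$ no solvable quotient detects all automorphisms: consider $x_1\mapsto x_1w$ with $1\ne w\in\langle x_2,x_3\rangle^{(d)}$. Rank two is special in that every automorphism comes from a surface homeomorphism. We show that all automorphisms coming from a given surface are detected by a single solvable quotient, whose derived length is bounded independently of the surface.

### Previous results

Let $K$ be the kernel of the map $F_n\to\mathbb Z$ that sends each generator to $1$. Let $\mathrm{Mod}_{g,1}\subset\mathrm{Aut}(F_{2g})$ be the mapping class group of the genus $g$ surface with one boundary component.

* The kernel of the action of $B_n$ on $F_n/K'$ is the kernel of the Burau representation. It is nontrivial for $n\geq5$, by Moody [14], Long–Paton [11] and Bigelow [2]. A recent preprint of Bharathram–Birman–Brendle [1] proves it trivial for $n=4$.
* The kernel of the action of $B_n$ on $F_n/F_n''$ is the kernel of the Gassner representation [4, Ch. 3]. To my knowledge, its triviality is open for $n\ge5$.
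* The kernel of the action of $\mathrm{Mod}_{g,1}$ on $F_{2g}/F_{2g}''$ is the kernel of the Magnus representation of the Torelli group [15, §6.8]. For $g\geq2$ it is nontrivial (Suzuki [20]) and infinitely generated (Church–Farb [6]). For $g\ge3$ the action remains unfaithful modulo every term of the lower central series of $F_{2g}'$ (McNeill [13]).
* Every nontrivial mapping class is detected in the homology of some finite solvable cover (Koberda [9]), and curves are distinguished in the same way (Boggi–Zalesskii [5]). These results use exhausting families of covers, which have unbounded derived length. Hadari [8] and Liu [10] prove stronger spectral statements for a pseudo-Anosov class, in a cover depending on that class.

I know of no earlier proof, for general $n$ or $g$, that some term of the derived series gives a faithful action.

### Results

Throughout, $S$ is a compact connected oriented surface with $\chi(S)<0$, and $\pi=\pi_1(S)$. An element of $\pi$ is *simple* if it is nontrivial and freely homotopic to a simple closed curve, possibly boundary-parallel. Put

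$$
N(S)=\begin{cases}\pi'&\text{if }S\text{ has genus }0,\\ [\pi,\pi']&\text{otherwise,}\end{cases}
\qquad R(S)=N(S)''.
$$

Then $R(S)\supseteq\pi^{(4)}$ always, and $R(S)=\pi^{(3)}$ in genus $0$.

**Theorem A.**

1. *$B_n$ acts faithfully on $F_n/K''$, and hence on $F_n/F_n^{(3)}$.*
2. *$\mathrm{Mod}_{g,1}$ acts faithfully on $F_{2g}/F_{2g}^{(4)}$.*
3. *A homeomorphism of $S$ that induces an inner automorphism of $\pi/R(S)$ is isotopic to the identity, by an isotopy that need not fix $\partial S$ pointwise.*
4. *If $S$ is closed and $d\geq4$, then $\mathrm{Out}(\pi)\to\mathrm{Out}(\pi/\pi^{(d)})$ is injective. The kernel of $\mathrm{Aut}(\pi)\to\mathrm{Aut}(\pi/\pi^{(d)})$ consists exactly of the conjugations by elements of $\pi^{(d)}$.*

By the Magnus embedding, part 1 says that a braid is determined by its Fox Jacobian over the metabelian group ring $\mathbb Z[F_n/K']$. The Burau and Gassner matrices are the Jacobians over $\mathbb Z[F_n/K]$ and $\mathbb Z[F_n/F_n']$.

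Theorem A follows from two statements about individual curves and arcs.

**Theorem B.** *Two simple elements of $\pi$ that are conjugate in $\pi/R(S)$ are conjugate in $\pi$.*

**Theorem C.** *Let $N\triangleleft\pi$ contain no simple element, and suppose that $\pi/N$ is left-orderable. Let $\beta_0,\beta_1$ be properly embedded arcs in $S$ with the same initial point and the same terminal point. If $\beta_1\beta_0^{-1}\in N''$, then $\beta_0$ and $\beta_1$ are homotopic relative to their endpoints.*

We also obtain a uniform version of Koberda's theorem.

**Corollary D.** *Suppose that $\partial S\neq\emptyset$, and let $f$ be a homeomorphism that is not isotopic to the identity. There is a finite characteristic cover of $S$, with solvable deck group of derived length at most $3$, on whose first homology no lift of $f$ acts trivially. In genus $0$ the deck group can be taken metabelian.*

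We do not settle the Gassner problem, and any improvement of our derived lengths would require doing so. For braids this is immediate. In higher genus, length $2$ fails by Suzuki's theorem, and for length $3$ we have the following.

**Proposition E.** *If $\mathrm{Mod}_{g,1}$ acts faithfully on $F_{2g}/F_{2g}^{(3)}$, then the Gassner representation of the pure braid group $P_g$ is faithful.*

### The method

As in [14, 11, 2], the task is to show that the intersections of two arcs cannot all cancel in a cover. As in [3, 8], we look at extremal terms: we order $\pi/N$ and take the highest translate of one lifted arc that meets the other.

The new step is a sweep-out of the cover that turns these extremal intersection points into directed paths in a graph without directed cycles. Such a path is determined by its set of edges, hence by its homology class. One further abelian cover therefore separates all the extremal intersection points, and the homology of that cover detects them.

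## 2. Monotone paths

**Lemma 1.** *Let $Z$ be a compact connected polyhedron, $\tau:Z\to\mathbb R$ a piecewise linear function, and $j:Z\to Y$ a continuous map. Suppose that $j$ sends every loop in a level set of $\tau$ to a null-homotopic loop. Let $P_0,P_1$ be paths in $Z$ with the same endpoints, along each of which $\tau$ is nondecreasing. If $P_1P_0^{-1}$ is null-homologous in $Z$, then $j(P_1P_0^{-1})$ is null-homotopic in $Y$.*

*Proof.* Triangulate $Z$ so that $\tau$ is affine on simplices. Let $t_1<\dots<t_m$ be its values at the vertices, and put $t_0=-\infty$, $t_{m+1}=\infty$. Over each interval $(t_i,t_{i+1})$ the map $\tau$ is a trivial bundle, and $U_i=\tau^{-1}((t_{i-1},t_{i+1}))$ deformation retracts to $\tau^{-1}(t_i)$.

Collapse each component of each level set to a point. This gives a map $r:Z\to\Gamma$ onto a finite graph, the Reeb graph [16]. Its vertices are the components of the sets $\tau^{-1}(t_i)$, and its edges are the components of the sets $U_i\cap U_{i+1}$. Van Kampen's theorem, applied to the components of the $U_i$, shows that the kernel of $r_*:\pi_1Z\to\pi_1\Gamma$ is normally generated by loops in the sets $\tau^{-1}(t_i)$. Thus $j_*$ kills $\ker r_*$.

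Subdivide $\Gamma$ at the images of the two endpoints, and orient its edges by increasing $\tau$. Each level of $\Gamma$ is a finite set. So, up to reparametrization, each $rP_i$ is a directed edge path. It uses no edge twice, and it traverses its edges in the order given by $\tau$. It is therefore determined by its $1$-chain.

The chain $rP_1-rP_0$ is null-homologous in a graph, so it is zero. Hence the two edge paths coincide, and $P_1P_0^{-1}\in\ker r_*$. ∎

## 3. Extremal intersections

Fix $N\triangleleft\pi$ and put $G=\pi/N$. Let $p:\widetilde S\to S$ be the cover with group $N$, on which $G$ acts from the left. Let $\widehat S\to\widetilde S$ be the universal abelian cover, so that $\pi_1\widehat S=N'$.

Fix also a subgroup $C\le G$ and a $G$-invariant total order on $G/C$. Let $q:E=C\backslash\widetilde S\to S$ be the intermediate cover. In this section we assume:

> $(*)$ If $q$ has a section over a compact connected polyhedron $X\subseteq S$, then every loop in $X$ that lifts to a loop in $\widetilde S$ is null-homotopic in $S$.

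Arcs and curves are smooth. An *elevation* of a compact arc or closed curve is a component of its preimage in a cover.

**Proposition 2.** *Let $A\subset S$ be a compact embedded arc, and let $B$ be a compact embedded arc or simple closed curve transverse to $A$. Let $\widetilde A,\widetilde B\subset\widetilde S$ be elevations. Suppose that $\widetilde B$ has stabilizer $C$ and that*

$$\widetilde A\cap g\widetilde B=\emptyset\quad\text{whenever }gC>C.$$

*Let $a\subset\widetilde A$ and $b\subset\widetilde B$ be paths from a point $x$ to a point $y$. If $ab^{-1}$ is null-homologous in $\widetilde S$, then it is null-homotopic.*

*Proof.* **Step 1: a height function on $E$.** For $\tilde z\in\widetilde S$, the fibre of $q$ over $p(\tilde z)$ consists of the points $Cg^{-1}\tilde z$ with $gC\in G/C$. Order these points as the cosets are ordered. Replacing $\tilde z$ by $k\tilde z$ replaces each label $gC$ by $kgC$, so the order does not depend on $\tilde z$. It is preserved by path lifting.

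Triangulate $S$ so that $A$ and $B$ are subcomplexes, and lift the triangulation to the covers. The fibre of $q$ over a vertex is a countable totally ordered set, so it admits a strictly increasing map to $\mathbb R$. Choose one such map for each vertex, and extend affinely over simplices to obtain $h:E\to\mathbb R$. Convex combinations preserve strict inequalities, so

$$h\text{ is strictly increasing on every fibre of }q.\tag{1}$$

**Step 2: a monotone family of functions on $S$.** The elevations $\widetilde A$ and $\widetilde B$ define sections $s_A:A\to E$ and $s_B:B\to E$. For $B$ this uses that $\widetilde B$ has stabilizer $C$.

Let $z\in A\cap B$, and let $\tilde z\in\widetilde A$ lie over $z$. Then $\tilde z\in g\widetilde B$ for some $g$, and $gC\leq C$ by hypothesis. Hence

$$s_B(z)=Cg^{-1}\tilde z\ \le\ C\tilde z=s_A(z).$$

By choosing values at vertices, we can therefore find functions $u_0\le u_1$ on $S$, affine on simplices, with

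$$u_0|_B=h\circ s_B,\qquad u_1|_A=h\circ s_A.$$

Give $S\times[0,1]$ the standard prism triangulation, with no new vertices. Let $u$ be the function that is affine on its simplices and satisfies $u(\cdot,i)=u_i$ for $i=0,1$. Every $3$-simplex contains an edge $\{v\}\times[0,1]$, and on that simplex $\partial u/\partial t=u_1(v)-u_0(v)\geq0$.

Extend $u$ to $S\times\mathbb R$ by $u(z,t)=u_0(z)+t$ for $t\le0$ and $u(z,t)=u_1(z)+t-1$ for $t\geq1$. Then $u$ is piecewise linear, and each $u(z,\cdot):\mathbb R\to\mathbb R$ is nondecreasing and onto.

**Step 3: the sweep-out.** Choose a finite connected subcomplex $W\subset\widetilde S$ that contains $a$ and $b$ and in which $ab^{-1}$ is null-homologous. Put

$$Z=\{(w,t)\in W\times\mathbb R:\ h(Cw)=u(p(w),t)\}.$$

This is a compact polyhedron. Let $j:Z\to W$ and $\tau:Z\to\mathbb R$ be the projections. Every fibre of $j$ is a point or a compact interval. By the Vietoris–Begle theorem [19, §6.9], a surjection of compact polyhedra with contractible fibres induces isomorphisms on homology. So $Z$ is connected and $j_*:H_1(Z)\to H_1(W)$ is an isomorphism.

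Consider a component of a level set $\tau^{-1}(t)$. Its image in $E$ lies in $\{e:h(e)=u(q(e),t)\}$. By (1), this set meets each fibre of $q$ at most once. Thus $q$ maps that image homeomorphically onto a compact connected polyhedron $X\subseteq S$, and so $q$ has a section over $X$. By $(*)$, the map $j$ sends every loop in a level set of $\tau$ to a loop that is null-homotopic in $\widetilde S$.

**Step 4: two monotone paths.** By construction, $b\times\{0\}$ and $a\times\{1\}$ lie in $Z$. For $w\in\{x,y\}$ we have $u_0(p(w))=h(Cw)=u_1(p(w))$, so $\{w\}\times[0,1]\subset Z$. The concatenations

$$P_0=(b\times\{0\})\cdot(\{y\}\times[0,1]),\qquad P_1=(\{x\}\times[0,1])\cdot(a\times\{1\})$$

both run from $(x,0)$ to $(y,1)$, with $\tau$ nondecreasing. The loop $P_1P_0^{-1}$ projects to $ab^{-1}$, so it is null-homologous in $Z$. By Lemma 1, $ab^{-1}$ is null-homotopic in $\widetilde S$. ∎

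Call two transverse arcs, lines or curves in $S$ *tight* if any lift of the first to the universal cover meets any lift of the second at most once. Distinct geodesics in a hyperbolic metric are tight. Also, a simple arc or curve can be isotoped, relative to its endpoints, to be tight with every member of a given finite system of disjoint proper arcs. To do so, minimize the total number of intersections and apply the innermost bigon argument [7, §1.2].

**Corollary 3.** *Let $B$ be a compact embedded arc or simple closed curve with a simply connected elevation $\widetilde B$ whose stabilizer is $C$. Let $\alpha$ be a compact embedded arc or an injectively immersed line, tight with $B$, and let $\tilde\alpha$ be a lift to $\widetilde S$. Suppose that*

$$\{gC:\ \tilde\alpha\cap g\widetilde B\neq\emptyset\}$$

*has a largest element. Then some lift of $\alpha$ to $\widehat S$ meets some elevation of $B$ in exactly one point.*

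*Proof.* After translating $\tilde\alpha$, the largest element is $C$. Choose $x\in\tilde\alpha\cap\widetilde B$. Lift $\tilde\alpha$ and $\widetilde B$ to $\hat\alpha$ and $\widehat B$ through a common point of $\widehat S$ over $x$. Both lifts project injectively to $\widetilde S$.

Suppose that they meet again, over a point $y\ne x$. Let $a\subset\tilde\alpha$ and $b\subset\widetilde B$ run from $x$ to $y$. The loop $ab^{-1}$ lifts to a loop in $\widehat S$, so it is null-homologous in $\widetilde S$. By Proposition 2, applied to a compact subarc of $\alpha$, it is null-homotopic. This contradicts tightness. ∎

## 4. Verifying the hypotheses

An element of a free abelian group is *primitive* if it belongs to a basis.

**Lemma 4.** *Let $G=\pi/N(S)$, let $\bar c\in G$ be the image of a simple element $c$, and put $C=\langle\bar c\rangle$.*

1. *The element $\bar c$ has infinite order, is not a square, and is not conjugate to its inverse.*
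2. *For each homomorphism $\omega:G\to\mathbb Z$ with $\omega(\bar c)=0$, there is a $G$-invariant total order on $G/C$ such that $\omega(g)<\omega(k)$ implies $gC<kC$.*

*Proof.* The group $H=G/G'=H_1(S)$ is free abelian, and $G'$ is central. In genus $0$ we have $G'=1$. Otherwise let $a_i,b_i$ be standard generators for the handles. Then $G'=\Lambda^2H$ if $\partial S\ne\emptyset$, and $G'=\Lambda^2H/\langle\sum_i a_i\wedge b_i\rangle$ if $S$ is closed. In every case $G'$ is free abelian.

Represent $c$ by a simple closed curve in the interior of $S$. If the curve is nonseparating, or has a component of $\partial S$ on each side, then some closed curve or proper arc crosses it exactly once. So $\bar c$ has primitive image in $H$. This covers genus $0$.

Otherwise, for suitable standard generators, $c^{\pm1}$ is conjugate to $[a_1,b_1]\cdots[a_m,b_m]$ with $m\geq1$. If $S$ is closed, $m$ is less than the genus. So $\bar c=\pm\sum_{i\le m}a_i\wedge b_i$ is primitive in $G'$. In both cases part 1 follows.

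In both cases we also have $C\triangleleft CG'\triangleleft G$ with free abelian quotients. Order these two quotients. Let $P$ consist of the elements that are positive in $G/CG'$, together with the elements of $CG'$ that are positive in $CG'/C$. Then

$$PP\subseteq P,\qquad CPC=P,\qquad G=P\sqcup C\sqcup P^{-1}.$$

So declaring $gC<kC$ when $g^{-1}k\in P$ defines an invariant total order. For part 2, compare cosets first by $\omega$, and use this order to break ties. ∎

**Lemma 5.** *Condition $(*)$ holds in each of the following cases.*

1. *$N$ contains no simple element, and $C=1$.*
2. *$N=N(S)$, and $C=\langle\bar c\rangle$ for a simple element $c$.*

*Proof.* Since $q$ has a section over $X$, the image of $\pi_1X$ in $G$ lies in a conjugate of $C$. Replace $X$ by a regular neighbourhood, and add the discs bounded by its null-homotopic boundary circles. This does not change the image of $\pi_1X$ in $\pi$, and $X$ is now a $\pi_1$-injective subsurface. If $X$ is a disc, we are done.

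Otherwise $\pi_1X$ contains a simple element. In case 1 that element would lie in $N$, which is impossible.

In case 2, suppose first that $X$ is an annulus. Its core has infinite order in $G$ by Lemma 4, so $\pi_1X\cap N=1$, as required. If $X$ is not an annulus, it contains a $\pi_1$-injective pair of pants. The boundary curves give simple elements $y_1,y_2,y_3\in\pi_1X$ with $y_1y_2y_3=1$. After a common conjugation, their images in $G$ are $\bar c^{\,m_1},\bar c^{\,m_2},\bar c^{\,m_3}$ with $m_1+m_2+m_3=0$. None of these images is a square, by Lemma 4. So all three exponents are odd, a contradiction. ∎

## 5. Arcs: proof of Theorem C

Take $C=1$ and a left-invariant order on $G=\pi/N$. Condition $(*)$ holds by Lemma 5.

Let $\alpha_1,\alpha_2$ be the two proper arcs parallel to $\beta_0$ that bound a rectangular neighbourhood of it. Isotope $\beta_1$, relative to its endpoints, to be tight with both.

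Suppose that $\beta_1$ meets $\alpha_i$. The set of cosets in Corollary 3 is then finite and nonempty. So there are lifts $\hat\alpha_i,\hat\beta_1\subset\widehat S$ that cross exactly once. Let $\hat\beta_0$ be the lift of $\beta_0$ with the same initial point as $\hat\beta_1$.

Since $\beta_1\beta_0^{-1}$ lies in the normal subgroup $N''=(\pi_1\widehat S)'$, the path $\hat\beta_1\hat\beta_0^{-1}$ is a null-homologous loop in $\widehat S$. But $\hat\beta_0$ misses $\hat\alpha_i$, so this loop has intersection number $\pm1$ with the proper arc $\hat\alpha_i$. This is a contradiction.

Hence $\beta_1$ misses $\alpha_1\cup\alpha_2$. It therefore lies in the rectangle, and is homotopic to $\beta_0$. ∎

## 6. Closed curves: proof of Theorem B

Put $N=N(S)$. Let $c_0,c_1$ be the two simple elements. After conjugating one of them, we have $c_0^{-1}c_1\in N''$. Represent them by simple closed curves $\gamma_0,\gamma_1$ in the interior of $S$. It suffices to prove that these curves are isotopic as unoriented curves, since Lemma 4 rules out $c_1$ being conjugate to $c_0^{-1}$.

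Let $C=\langle\bar c_0\rangle=\langle\bar c_1\rangle$. Condition $(*)$ holds by Lemma 5. Let $S^*$ be the cover of $S$ with group

$$L=\langle c_0\rangle N'=\langle c_1\rangle N'.$$

Each $\gamma_i$ lifts to a closed curve $\gamma_i^*\subset S^*$ representing $c_i\in L$. Since $N''\subseteq L'$,

$$[\gamma_0^*]=[\gamma_1^*]\quad\text{in }H_1(S^*).\tag{2}$$

The deck group of $\widehat S\to S^*$ is infinite cyclic, generated by $c_1$. So the full preimage of $\gamma_1^*$ in $\widehat S$ is a single line $\hat\gamma_1$. Its image $\tilde\gamma_1\subset\widetilde S$ is a line with stabilizer $C$.

Given a homomorphism $\omega:G\to\mathbb Z$, choose a map $S\to\mathbb R/\mathbb Z$ inducing it. Lift this map to $\eta:\widetilde S\to\mathbb R$, so that $\eta(gz)=\eta(z)+\omega(g)$. A *test path* is one of the following:

* a properly embedded arc, in which case we put $\omega=0$;
* an injectively immersed line, together with a homomorphism $\omega$ that vanishes on $C$, such that $\eta\to-\infty$ along both ends of every lift of the line.

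**Lemma 6.** *A test path $\alpha$ that misses $\gamma_0$ and is tight with $\gamma_1$ also misses $\gamma_1$.*

*Proof.* Suppose that $\alpha$ meets $\gamma_1$. Order $G/C$ as in Lemma 4 and fix a lift $\tilde\alpha$. We claim that the nonempty set $\{gC:\tilde\alpha\cap g\tilde\gamma_1\ne\emptyset\}$ has a largest element.

For an arc, the set is finite. For a line, note that $|\eta|\le D$ on $\tilde\gamma_1$ for some $D$, because $\omega(C)=0$. So for each integer $m$, the translates $g\tilde\gamma_1$ with $\omega(g)\geq m$ can meet $\tilde\alpha$ only where $\eta\ge m-D$. That part of $\tilde\alpha$ lies in a compact subarc, which meets only finitely many translates. This proves the claim.

By Corollary 3, and after applying a deck transformation, some lift $\hat\alpha$ crosses $\hat\gamma_1$ exactly once. Its projection $\alpha^*$ to $S^*$ crosses $\gamma_1^*$ exactly once and misses $\gamma_0^*$.

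Moreover, $\alpha^*$ is proper. For a line this holds because $\omega$ vanishes on $L$, so $\eta$ induces a function on $S^*$ that tends to $-\infty$ along both ends of $\alpha^*$. Intersection number with $\alpha^*$ is therefore well defined on $H_1(S^*)$. This contradicts (2). ∎

We now treat three cases.

**Genus zero.** Each side of $\gamma_0$ contains a component of $\partial S$. On each side, join those components in a tree pattern by disjoint proper arcs that miss $\gamma_0$. Cutting $S$ along these arcs leaves an annulus with core $\gamma_0$. Isotope $\gamma_1$ to be tight with the arcs. By Lemma 6 it lies in the annulus, so it is isotopic to $\gamma_0$.

**Closed surfaces.** Fix a hyperbolic metric and take $\gamma_0,\gamma_1$ to be geodesics. Suppose that $\gamma_0\ne\gamma_1$.

Each component of $S\setminus\gamma_0$ has positive genus and one or two ends. It therefore deformation retracts onto a chain of at least two simple closed geodesics, in which consecutive curves meet once and other pairs are disjoint. The complement in $S$ of these chains is an open annulus around $\gamma_0$. Hence $\gamma_1$ crosses some curve $\delta$ of a chain transversally. (If $\gamma_1$ belongs to a chain, take $\delta$ to be a neighbour.)

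Let $\varepsilon$ be a neighbour of $\delta$ in its chain, and let $\omega$ be algebraic intersection with $\varepsilon$. Then $\omega(C)=0$, because $\varepsilon$ misses $\gamma_0$. Orient $\delta$ so that $\omega(\delta)=-1$.

Cut $S$ along $\gamma_0\cup\delta$. The curve $\varepsilon$ becomes an arc joining the two copies of $\delta$. These copies are therefore two boundary components of a geodesic pair of pants in the cut surface. In a hyperbolic pair of pants there is a simple complete geodesic whose ends spiral onto two given boundary components in prescribed directions [21, §3.9]. We obtain a simple geodesic line $\alpha\subset S\setminus\gamma_0$, both of whose ends spiral onto $\delta$ in the direction of its orientation.

Each turn around $\delta$ lowers $\eta$ by one, so $\alpha$ is a test path. It is tight with $\gamma_1$, since both are geodesics. It meets $\gamma_1$, since it spirals onto $\delta$ and $\delta$ crosses $\gamma_1$ transversally. This contradicts Lemma 6.

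**Positive genus with boundary.** Attach a one-holed torus to each boundary component, obtaining a closed surface $S^+$. The inclusion sends $R(S)$ into $R(S^+)$, so the two curves are isotopic in $S^+$. Choose a hyperbolic metric on $S^+$ in which $\partial S$ is geodesic. The geodesic representatives of the two curves in $S$ are also geodesics of $S^+$, so they coincide. This proves Theorem B. ∎

## 7. Mapping class groups

**Proof of Theorem A, parts 1 and 2.** Let $N$ be as in Theorem C, and place the base point on a boundary component $\partial_0$. Suppose that a homeomorphism $f$ fixes $\partial_0$ pointwise and acts trivially on $\pi/N''$.

The group $\pi$ is generated by proper arcs $\beta$ with endpoints on $\partial_0$, closed up along $\partial_0$. For each such arc, $f(\beta)\beta^{-1}\in N''$. By Theorem C, $f$ acts trivially on $\pi$.

For part 1, let $S$ be a disc with $n\geq2$ holes and take $N=K$. The quotient is $\mathbb Z$, and a simple closed curve enclosing $m\geq1$ holes maps to $\pm m$. For part 2, take $N=N(S)$. It contains no simple element by Lemma 4. The quotient is an extension of one free abelian group by another, so it is left-orderable. The actions of $B_n$ on $F_n$ and of $\mathrm{Mod}_{g,1}$ on $F_{2g}$ are faithful, so both statements follow.

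**Part 3.** By Theorem B, the homeomorphism fixes the homotopy class of every oriented simple closed curve. In particular it acts trivially on homology, and it preserves each boundary component and the orientation of $S$. By the Alexander method [7, §§2.3 and 3.4], such a homeomorphism is isotopic to the identity. The hyperelliptic involutions of small surfaces, which fix all unoriented curves, are excluded by their action on homology.

**Part 4.** By the Dehn–Nielsen–Baer theorem, every outer automorphism of $\pi$ is induced by a homeomorphism. So part 3 gives the statement about $\mathrm{Out}(\pi)$. It remains to show that $\pi/\pi^{(d)}$ has trivial centre.

Put $M=\pi^{(d-1)}$ and $Q=\pi/M$. The group $Q$ is torsion-free, because every $\pi^{(i)}/\pi^{(i+1)}$ is the first homology of an orientable surface. It is finitely generated, solvable and not virtually cyclic, so it has one end. The cover of $S$ with group $M$ is therefore a one-ended surface without boundary. Hence its intersection form on $V=M/M'\neq0$ is nondegenerate.

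Suppose that $1\ne g\in Q$ fixes $v\in V$. For any $w\in V$ we have $v\cdot w=(g^kv)\cdot w$. This vanishes for large $k$, because cycles have compact support. Thus $v=0$.

A central element of $\pi/M'$ acts trivially on $V$, so its image in $Q$ is trivial. It is then an element of $V$ fixed by $Q$, so it is trivial. ∎

**Proof of Corollary D.** Let $d=3$ in genus $0$ and $d=4$ otherwise. Let $\varphi$ be an automorphism of the free group $\pi$ induced by $f$. By the proof of part 3, there is a simple element $c$ such that $c$ and $\varphi(c)$ are not conjugate in $\pi/\pi^{(d)}$.

Free solvable groups are conjugacy separable [17]. So $c$ and $\varphi(c)$ remain nonconjugate modulo some characteristic subgroup $J\supseteq\pi^{(d)}$ of finite index. Put

$$M=J\pi^{(d-1)},\qquad\Delta=\pi/M,\qquad V=M/M'.$$

The finite group $\Delta$ has derived length at most $d-1$. Since $M'\subseteq J$, the automorphism $\varphi$ is not inner on $\pi/M'$.

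Suppose that some lift of $f$ to the cover with group $M$ acts trivially on its homology $V$. After composing $\varphi$ with an inner automorphism, we may assume that $\varphi$ acts trivially on $V$. Let $n\ge2$ be the rank of $\pi$. The chain complex of the corresponding cover of a wedge of $n$ circles gives an exact sequence

$$0\to V\to(\mathbb Z\Delta)^n\to\mathbb Z\Delta\to\mathbb Z\to0.$$

Thus $V\otimes\mathbb Q$ contains the regular representation, and $\Delta$ acts faithfully on $V$. It follows that $\varphi$ also acts trivially on $\Delta$. So $x\mapsto\varphi(x)x^{-1}$ defines a $1$-cocycle $\Delta\to V$.

Dimension shifting in Tate cohomology gives $H^1(\Delta;V)\cong\widehat H^{-1}(\Delta;\mathbb Z)=0$. Hence $\varphi$ is inner on $\pi/M'$, a contradiction. ∎

**Proof of Proposition E.** We use the embedding of pure braids obtained by attaching a handle to each hole, as in [6, 13].

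Let $\sigma\neq1$ lie in the Gassner kernel of $P_g$. Then $\sigma$ acts trivially on $F_g/F_g''$, fixes $x_1\cdots x_g$, and has the form $\sigma(x_i)=w_ix_iw_i^{-1}$. The centralizer of $x_i$ in $F_g/F_g''$ is $\langle x_i\rangle$ [12]. So we may choose every $w_i$ in $F_g''$.

Define an injection $\iota:F_g\to F_{2g}$ by $\iota(x_i)=[a_i,b_i]$. Let $\varphi$ be the endomorphism of $F_{2g}$ that conjugates both $a_i$ and $b_i$ by $\iota(w_i)$. Then $\varphi\iota=\iota\sigma$. The image of $\varphi$ contains $\iota(F_g)$, and hence all the $a_i$ and $b_i$. Since $F_{2g}$ is Hopfian, $\varphi$ is an automorphism.

It fixes $\prod_i[a_i,b_i]$, so it belongs to $\mathrm{Mod}_{g,1}$, and it is nontrivial because $\sigma$ is. Finally, $\iota(F_g'')\subseteq F_{2g}^{(3)}$, so $\varphi$ acts trivially on $F_{2g}/F_{2g}^{(3)}$. ∎
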